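\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\dhalf}{D_t^{1/2}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dom}{\mathsf{D}}
\newcommand{\BMO}{\mathrm{BMO}}
\renewcommand{\Re}{\operatorname{Re}}
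\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\supp}{supp}

\title[The Kato problem with distributional coefficients]{The Kato square root problem for elliptic and parabolic operators with distributional coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35K41, 35J48; Secondary: 47A60, 47B44, 42B25}
\keywords{Kato square root problem, parabolic operator, local form, form boundedness, singular coefficients, hidden coercivity.}

\begin{document}

\begin{abstract}
We prove the Kato square root estimate for every elliptic or parabolic system of order $2m$ whose spatial form is bounded and coercive on $H^m(\R^n)$. The coefficients may be arbitrary distributions in space, and they need only be measurable in time.
\end{abstract}

\maketitle

\section{Introduction and the main result}

Let $n,m,N\geq 1$ and write $(x,t)\in\R^n\times\R=\ree$. This paper concerns parabolic systems
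\begin{equation}\label{op}
\cH:=\partial_t+L(t),\qquad L(t):=\sum_{|\alpha|,|\beta|\leq m}(-1)^{|\alpha|}\partial_x^\alpha\bigl(a_{\alpha\beta}(x,t)\,\partial_x^\beta\bigr),
\end{equation}
in which the $a_{\alpha\beta}(\cdot,t)$ are complex $N\times N$ matrices of distributions. No condition is imposed on the individual coefficients. We only ask that the form $\fa_t(u,v)=\langle L(t)u,v\rangle$ be bounded and coercive on $H^m:=H^m(\R^n;\IC^N)$, uniformly in $t$. The sole feature of the expression \eqref{op} that we use is that $\fa_t$ is \emph{local}, that is, it vanishes on pairs of functions with disjoint supports. The precise assumptions are \eqref{ellip} and \eqref{local} below.

Kato \cite{Kato} asked whether the square root of the operator defined by a bounded and coercive form always has the form domain as its domain, see also \cite{Lions}. McIntosh \cite{Mc72} showed that this is false for abstract forms. For differential operators the answer is positive when the coefficients are bounded functions \cite{CMM,AHLMcT,AHMT}. However, many differential operators with unbounded coefficients have bounded forms. Here are three examples.
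\begin{enumerate}
\item For $m=N=1$, Maz'ya and Verbitsky \cite{MV} determined all distributional coefficients for which the form is bounded. Their class contains anti-symmetric leading parts in $\BMO$, divergence-free drifts in $\BMO^{-1}$, and drifts and potentials subject to capacitary conditions.
\item A simple member of that class is $-\Delta+c|x|^{-2}$, $n\geq3$. It is coercive for all $c\in\IC$ with $\Re c>-(n-2)^2/4$, and the potential has the same scaling as the Laplacian.
\item For $n=3$ and bounded $b$, the form $\int_\R b(x_1,t)\,(\partial_1u\,\overline{\partial_1v})(x_1,0,0)\dd x_1$ is bounded on $H^2$. Indeed, $\int_{\R^2}\xi_1^2|\xi|^{-4}\dd\xi_2\dd\xi_3=\pi$. Here the coefficient is a measure on a line, and boundedness depends on the derivative being tangential.
\end{enumerate}
For $m\geq2$ we know of no description of the admissible coefficients. The question left open between the counterexample and the positive results is whether Kato's conjecture can fail for any differential operator with form domain $H^m$. We show that it cannot.

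\subsection{Statement of our main result}
Let $\E$ be the space of all $u\in L^2(\R;H^m)$ whose half-order time derivative $\dhalf u$ is square integrable. Definitions are given in Section \ref{prelim} and Section \ref{form}.

\begin{thm}\label{main}
Assume that the forms $\fa_t$ satisfy \eqref{ellip} and \eqref{local}. Then the part of $\cH$ in $L^2(\ree;\IC^N)$ is maximal accretive, $\dom(\sqrt{\cH})=\E$, and
\[
\|\sqrt{\cH}\,u\|_2\sim\|u\|_2+\|\nabla_x^mu\|_2+\|\dhalf u\|_2\qquad(u\in\E).
\]
The implicit constants depend only on $n$, $m$, $N$ and the constants in \eqref{ellip}. The same holds for $\cH^*$.
\end{thm}

\begin{cor}\label{cor}
\begin{enumerate}
\item[(i)] Let $\fa$ be a bounded, coercive and local form on $H^m$, and let $L$ be the associated operator in $L^2(\R^n;\IC^N)$. Then $\dom(\sqrt L)=H^m$ and $\|\sqrt L\,u\|_2\sim\|u\|_{H^m}$.
\item[(ii)] Suppose that \eqref{ellip} holds with $\|\nabla^m\cdot\|_2$ in place of the $H^m$ norm. Then the domains in Theorem \ref{main} and in \textup{(i)} are unchanged, and
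\[
\|\sqrt\cH\,u\|_2\sim\|\nabla_x^mu\|_2+\|\dhalf u\|_2,\qquad\|\sqrt L\,u\|_2\sim\|\nabla^mu\|_2 .
\]
\end{enumerate}
\end{cor}

The hypotheses cannot be relaxed much. Since $\fa(u,v)=\langle\sqrt Lu,\sqrt{L^*}v\rangle$, the conclusion of (i) for $L$ and $L^*$ forces $\fa$ to be bounded on $H^m$. By \cite{Mc72}, boundedness and coercivity do not suffice for general forms.

For bounded coefficients, Corollary \ref{cor} (i) is due to Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMcT} if $m=N=1$, and it was extended to systems of any order in \cite{AHMT}. The second order parabolic problem was solved by Nystr\"om \cite{N1} for time-independent coefficients, and by Auscher, Egert and Nystr\"om \cite{AEN} for time-dependent ones. A second proof, which includes weights, is in \cite{AAEN}.

The closest earlier results are those of Escauriaza and Hofmann \cite{EH} in the elliptic case, and of Ataei and Nystr\"om \cite{AN} in the parabolic case. They treat $m=N=1$ and $\fa_t(u,v)=\int(S+D)\nabla u\cdot\overline{\nabla v}$, with $S$ bounded and coercive, and $D$ real, anti-symmetric and in $\BMO$ in the variable $x$. These forms are bounded by compensated compactness \cite{CLMS}, so both results are contained in Corollary \ref{cor} (ii). Singular lower order terms have been considered under subordination conditions in \cite{GHN}, under smallness in critical Lebesgue spaces in \cite{BHLMP}, for classes of potentials in \cite{Bailey}, and in the form of Robin conditions in \cite{BR}. Other recent work treats kinetic operators \cite{N2}, fractional operators \cite{Haardt} and $L^p$ bounds \cite{BEK}, all with bounded coefficients. To our knowledge, Corollary \ref{cor} (i) is new even for $m=N=1$, where it covers every coercive operator in the class of \cite{MV}.

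\subsection{The proof of Theorem \ref{main}}
Our starting point is the strategy of \cite{AN}, which builds on \cite{N1,AAEN} and separates time from space. The spatial operator, however singular, is estimated on each time slice through the boundedness of its form. The time derivative is recovered by testing with $(1+\theta H_t)u$, where $H_t$ is the Hilbert transform. This is the hidden coercivity of Kaplan \cite{Kaplan}, and as in \cite{AN} we also use it on cylinders $Q\times\R$.

In \cite{EH,AN}, the John--Nirenberg inequality then leads back to a Carleson measure estimate, which is proved by a $T(b)$ argument. That route is not available here. The operator $L(t)$ need not annihilate polynomials of degree less than $m$, so the principal part involves all Taylor coefficients of the function. The embedding needed for the lower ones is capacitary, and example (3) shows that the components of a derivative cannot be treated separately.

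We argue differently. The Kato estimate is reduced to Lemma \ref{key}, which says that a function in $\E$ is approximated by local solutions of $\cH u=0$ with square summable errors. This is an analogue of a theorem of Dorronsoro \cite{Dor}. After replacing the function by a sum of splines on a random tree of boxes, each box carries a polynomial. To each box we attach two quadratic forms on the space of polynomials. The first, $Y$, controls the size of $L(t)P$, and it obeys an exact inequality between a box and its children because $\fa_t$ is local. The second, $O$, is the least cost of correcting $P$ to an approximate solution. Hidden coercivity gives $O\lesssim Y$. The infimal convolutions of $O$ with multiples of $Y$ then yield a telescoping estimate, and Cramer's rule converts it into the estimate we need. Neither Carleson's embedding theorem nor a stopping time is used.

Some of these ingredients have precedents. Averaging over random grids and absorbing the bad part is the method of Nazarov, Treil and Volberg \cite{NTV}. The forms $Y$ and $O$ are storage functions in the sense of Willems \cite{Willems}. Culiuc and Treil \cite{CT} used the polynomial dependence of a matrix inverse on a parameter to prove a matrix Carleson embedding theorem, and Lemma \ref{cramer} is in the same spirit.

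\subsection{Organization of the paper}
Section \ref{prelim} fixes the setting. Section \ref{LP} contains the Littlewood--Paley theory on random grids. Maximal accretivity is proved in Section \ref{form}. In Section \ref{localsec} we compare the resolvents of $\cH$ with local solutions, and in Section \ref{principal} we prove the estimates for the principal part. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{proof}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
Functions take values in $\IC^N$, except for cut-off functions, which are real. We write $\nabla=\nabla_x$. The symbols $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\R^n)$ or $L^2(\ree)$ according to context. Cubes and rectangles are open, with sides parallel to the axes. Elements of $H^k_0(Q)$ are extended by zero. We put
\[
[u,v]:=\sum_{l=1}^n\langle\partial_{x_l}^mu,\partial_{x_l}^mv\rangle,\qquad[u]:=[u,u]^{1/2}.
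\]
By Plancherel's theorem, $[u]\sim\|\nabla^mu\|_2$. If the rectangle $Q$ has sides at most $r\leq1$, then Poincar\'e's inequality gives
\begin{equation}\label{poincare}
\|u\|_2\lesssim r^m[u],\qquad\|u\|_{H^m}\sim[u]\qquad(u\in H^m_0(Q)).
\end{equation}
For $i\geq0$, let $\cI_i$ be the family of intervals $2^{-2mi}(l,l+1)$, $l\in\Z$. The operator $\cA_i$ averages in $t$ over these intervals.

\subsection{Convention concerning constants}
The structural constants are $n$, $m$, $N$ and the numbers $c_1,c_2$ in \eqref{ellip}. Constants implicit in $\lesssim$ and $\sim$ depend on nothing else. In particular, they never depend on the parameters $M$ and $\kappa$ introduced below.

\subsection{The energy spaces}
The operators $\dhalf$ and $H_t$ have the symbols $|\tau|^{1/2}$ and $\mathrm{i}\operatorname{sgn}\tau$. If $U$ is a cube or $\R^n$, then $\E(U)$ is the Hilbert space of all $u\in L^2(\R;H_0^m(U))$ with
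\[
\|u\|_\E^2:=\|u\|_{L^2(\R;H^m)}^2+\|\dhalf u\|_2^2<\infty .
\]
We set $\E:=\E(\R^n)$ and recall that $C_0^\infty(\ree)$ is dense in $\E$. We also need the space $\F$ of all $f\in L^2(\R;H^m)$ with
\[
\|f\|_\F^2:=\|f\|_2^2+[f]^2+\sum_{i\geq0}2^{2mi}\|f-\cA_if\|_2^2<\infty .
\]
Unlike $\E$, it contains functions that jump at dyadic times.

\begin{lem}\label{EF}
We have $\|f\|_\F\lesssim\|f\|_\E$. If $Q$ is a cube of side $2^{-j}$, $I\in\cI_j$ and $f\in\E(Q)$, then also $\|1_If\|_\F\lesssim\|f\|_\E$.
\end{lem}

\begin{proof}
By Jensen's inequality,
\[
2^{2mi}\|f-\cA_if\|_2^2\leq2^{4mi}\iint_{|s-t|<2^{-2mi}}\|f(s)-f(t)\|_2^2\dd s\dd t .
\]
The sum over $i$ is controlled by $\iint\|f(s)-f(t)\|_2^2|s-t|^{-2}\dd s\dd t\sim\|\dhalf f\|_2^2$. For the second claim, $1_I$ commutes with $\cA_i$ if $i\geq j$. The terms with $i<j$ contribute $\lesssim2^{2mj}\|f\|_2^2\lesssim[f]^2$ by \eqref{poincare}.
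\end{proof}

\subsection{Assumptions on the coefficients}
Let $(\fa_t)_{t\in\R}$ be sesquilinear forms on $H^m$ such that $t\mapsto\fa_t(u,v)$ is measurable for all $u,v$. We assume that there are $c_1,c_2\in(0,\infty)$ such that, for all $t$,
\begin{equation}\label{ellip}
\Re\fa_t(u,u)\geq c_1\|u\|_{H^m}^2,\qquad|\fa_t(u,v)|\leq c_2\|u\|_{H^m}\|v\|_{H^m}\qquad(u,v\in H^m),
\end{equation}
and that
\begin{equation}\label{local}
\fa_t(u,v)=0\quad\text{if }u,v\in C_0^\infty(\R^n)\text{ have disjoint supports.}
\end{equation}
Let $U\subset\R^n$ be open. Approximating $v$ from $C_0^\infty(U)$, and then mollifying and truncating $u$, we see that
\begin{equation}\label{local2}
\fa_t(u,v)=\fa_t(v,u)=0\quad\text{if }u\in H^m,\ u=0\text{ a.e. in }U,\ v\in H^m_0(U).
\end{equation}
Suppose that $v\in H^m$ has compact support and that $u$ is of class $H^m$ near $\supp v$. We then define $\fa_t(u,v):=\fa_t(\chi u,v)$ and $\fa_t(v,u):=\fa_t(v,\chi u)$, where $\chi$ is a cut-off function equal to $1$ near $\supp v$. By \eqref{local2}, the choice of $\chi$ is irrelevant. In particular, $u$ may be a polynomial.

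\subsection{Polynomials and splines}
Let $\cP$ be the space of polynomials in $x$ of degree at most $m$ in each variable. Its dimension is $d:=N(m+1)^n$. Since $\partial_{x_l}^{2m}$ annihilates $\cP$, integration by parts gives
\begin{equation}\label{orth}
[u,v]=0\quad\text{if $u\in H^m$ agrees with an element of $\cP$ on a rectangle $Q$, and }v\in H_0^m(Q).
\end{equation}
A \emph{lattice} of mesh $\rho$ is a set $\Gamma=\rho(\omega+\Z^n)$. It divides $\R^n$ into cubes of side $\rho$. The \emph{hyperplanes of $\Gamma$} are those containing faces of these cubes. The \emph{B-splines of $\Gamma$} are the tensor products of the cardinal B-splines of degree $m$ with knots in $\Gamma$. Each belongs to $H^m$, has a closed cube of side $(m+1)\rho$ as its support, and has degree at most $m$ in each variable on every cube of $\Gamma$.

We use the standard quasi-interpolant $\Pi_\Gamma$, see \cite[Ch.~12]{Sch}. It is linear, it maps a compactly supported $g\in H^{m+1}$ to a combination of those B-splines whose supports meet $\supp g$, and
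\begin{equation}\label{spline}
\|g-\Pi_\Gamma g\|_2+\rho^m[g-\Pi_\Gamma g]\lesssim\rho^{m+1}\|\nabla^{m+1}g\|_2 .
\end{equation}

\section{Random grids and Littlewood--Paley theory}\label{LP}

The operator $\cH$ plays no role in this section. We fix a large integer $M$ and put $J:=M^2$.

\subsection{Random trees}
A \emph{node} is a triple $\Delta=(Q,I,j)$, where $j\geq0$, $I\in\cI_j$, and $Q$ is a non-empty rectangle with sides at most $2^{-j}$. We also write $\Delta$ for the set $Q\times I$. The node is \emph{regular} if $Q$ is a cube of side $2^{-j}$.

A \emph{subdivision} of $\Delta$ is a random pair $\sigma=(j',\Gamma)$. Here $j'$ is uniformly distributed in $\{j+J+1,\dots,j+2J\}$, and $\Gamma=2^{-j'}(\omega+\Z^n)$ with $\omega$ uniformly distributed in $[0,1)^n$ and independent of $j'$. The \emph{children} of $\Delta$ are the nodes $(Q\cap Q',I',j')$, where $Q'$ is a cube of $\Gamma$ meeting $Q$, and $I'\in\cI_{j'}$ lies in $I$.

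An \emph{input} for $(\Delta,\sigma)$ is a function $h$ on $\ree$ with the following properties. It vanishes for $t\notin I$, it satisfies $h=\cA_{j'}h$, and each $h(t)$ is a combination of B-splines of $\Gamma$ with supports in $Q$. The inputs form a finite-dimensional space. On each child, an input agrees with a time-independent element of $\cP$.

The \emph{random tree} with root $\Delta$ is obtained by iteration. Put $j_0:=j$ and $\cV_0:=\{\Delta\}$. Given $j_k$, draw $\sigma_{k+1}=(j_{k+1},\Gamma_{k+1})$ as above, with fresh randomness. Apply this one subdivision to all nodes in $\cV_k$, and let $\cV_{k+1}$ be the set of their children. For $i\geq j$, let $k(i)$ be the index $k$ with $j_k\leq i<j_{k+1}$. All quantities depending on the lattices below are Borel functions of their parameters, and $\Ex$ denotes expectation.

\begin{lem}\label{prob}
\begin{enumerate}
\item[(i)] A given integer belongs to $\{j_1,j_2,\dots\}$ with probability at most $1/J$.
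\item[(ii)] Conditionally on the sequence $(j_l)$, a given cube of side $r$ meets a hyperplane of one of $\Gamma_1,\dots,\Gamma_k$ with probability at most $2nr2^{j_k}$.
\end{enumerate}
\end{lem}

\begin{proof}
The probability that $j_{k+1}=a$ is $1/J$ times the probability that $a-2J\leq j_k<a-J$. This window contains at most one $j_k$, and (i) follows by summing over $k$. The probability in (ii) is at most $\sum_{l\leq k}nr2^{j_l}$.
\end{proof}

A sequence $(h_k)_{k\geq0}$ is \emph{adapted} if $h_k$ depends only on $\sigma_1,\dots,\sigma_{k+1}$ and is a sum of inputs for $(\Delta',\sigma_{k+1})$, $\Delta'\in\cV_k$. By \eqref{orth} and \eqref{poincare},
\begin{equation}\label{adapted}
[h_k,h_l]=0\quad(k\neq l),\qquad\|h_k\|_2\lesssim2^{-mj_k}[h_k].
\end{equation}
Given also $P\in\cP$ and $\Delta'\in\cV_k$, let $P_{\Delta'}\in\cP$ be the polynomial that agrees with $P+h_0+\dots+h_{k-1}$ on $\Delta'$. It depends only on $\sigma_1,\dots,\sigma_k$.

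\subsection{Approximation by adapted sequences}
For a regular node $\Delta=(Q,I,j)$, let $\F(\Delta)$ consist of all $w\in\F$ such that $w(t)\in H_0^m(Q)$ for a.e. $t\in I$ and $w(t)=0$ for $t\notin I$.

\begin{lem}\label{decomp}
Every $w\in\F(\Delta)$ can be written as $w=\sum_{i\geq j}w_i$ in $L^2$, where $w_i=\cA_iw_i\in L^2(I;H_0^{2m}(Q))$ and, with $b_i:=2^{mi}\|w_i\|_2$,
\[
\sum_ib_i^2\lesssim\|w\|_\F^2,\qquad\|\nabla^lw_i\|_2\lesssim2^{(l-m)i}b_i\quad(0\leq l\leq2m).
\]
\end{lem}

\begin{proof}
Let $T$ be the positive self-adjoint operator in $L^2(Q)$ with domain $H_0^{2m}(Q)$ and $\|Tu\|_2=\|\nabla^{2m}u\|_2$. The spaces $H_0^k(Q)$ interpolate, see \cite[\S4]{CHM}. Hence $\dom(T^{1/2})=H_0^m(Q)$ and $\|T^{1/2}u\|_2\sim[u]$. By scaling, the constants do not depend on $Q$.

Let $\pi_i$ be the spectral projection of $T$ for $[0,2^{2mi}]$. The operators $G_i:=\pi_i\cA_i$, $i\geq j$, are orthogonal projections in $L^2(Q\times I)$ that increase to the identity. Put $w_j:=G_jw$ and $w_i:=(G_i-G_{i-1})w$ for $i>j$. Then $\|\nabla^{2m}w_i\|_2\leq2^{2mi}\|w_i\|_2$, and the intermediate derivatives are bounded by interpolation. Finally,
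\[
\sum_ib_i^2\lesssim2^{2mj}\|w\|_2^2+\sum_{i\geq j}2^{2mi}\bigl(\|w-\pi_iw\|_2^2+\|w-\cA_iw\|_2^2\bigr)\lesssim\|w\|_\F^2
\]
by \eqref{poincare} and the spectral theorem.
\end{proof}

\begin{lem}\label{synth}
Let $r_i=\cA_ir_i\in L^2(\R;H^m)$, $i\geq0$, be finitely many functions. Put $r:=\sum r_i$ and $\beta^2:=\sum2^{2mi}\|r_i\|_2^2$. Then $\|r\|_\F^2\lesssim[r]^2+\beta^2$. If moreover $r_i\in L^2(\R;H^{2m})$ and $\gamma^2:=\sum2^{-2mi}\|\nabla^{2m}r_i\|_2^2$, then $[r]^2\lesssim\beta\gamma$.
\end{lem}

\begin{proof}
We have $\|r\|_2\lesssim\beta$ and $\|r-\cA_lr\|_2\leq\sum_{i>l}\|r_i\|_2$. Integration by parts gives $[r]^2\lesssim\sum_{i\leq l}\|\nabla^{2m}r_i\|_2\|r_l\|_2$. Both claims now follow from Young's inequality for sequences.
\end{proof}

\begin{lem}\label{approx}
Let $M$ be larger than a structural constant, let $\Delta$ be regular, and let $w\in\F(\Delta)$. There is an adapted sequence on the random tree with root $\Delta$ such that $h:=\sum_kh_k$ converges in $\F$ and
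\[
\Ex\|w-h\|_\F^2\lesssim M^{-1/2}\|w\|_\F^2,\qquad\Ex\sum_k[h_k]^2\lesssim\|w\|_\F^2 .
\]
\end{lem}

\begin{proof}
Let $w_i$ and $b_i$ be as in Lemma \ref{decomp}. Call $i\geq j$ \emph{good} if no $j_k$ with $k\geq1$ lies in $(i-M,i+2M)$. By Lemma \ref{prob} (i), $i$ fails to be good with probability at most $3/M$.

\emph{Step 1: cut-offs.} We choose two smooth functions $\zeta_i,\eta_i:\R^n\to[0,1]$. The function $\zeta_i$ vanishes within distance $2^{-i-M}$ of $\R^n\setminus Q$, and it equals $1$ beyond three times that distance. The function $\eta_i$ vanishes within distance $2^{-i}$ of the hyperplanes of $\Gamma_1,\dots,\Gamma_{k(i)}$, and it equals $1$ beyond three times that distance. If $k(i)=0$, then $\eta_i:=1$. Mollifying indicator functions, we can arrange that $|\nabla^l\zeta_i|\lesssim2^{l(i+M)}$ and $|\nabla^l\eta_i|\lesssim2^{li}$ for $l\leq2m$. Put
\[
g_i:=\eta_i\zeta_iw_i\quad\text{if $i$ is good},\qquad g_i:=0\quad\text{otherwise}.
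\]
Poincar\'e's inequality in strips along the faces of $Q$ gives
\[
\|\nabla^l((1-\zeta_i)w_i)\|_2\lesssim2^{-(i+M)(2m-l)}\|\nabla^{2m}w_i\|_2\lesssim2^{-M(2m-l)}2^{(l-m)i}b_i
\]
for $l\leq2m$. Consequently,
\begin{equation}\label{gi}
\|\nabla^lg_i\|_2\lesssim2^{(l-m)i}b_i\qquad(0\leq l\leq2m).
\end{equation}
Fix $x$ and condition on a sequence $(j_l)$ for which $i$ is good. If $k(i)\geq1$, then $j_{k(i)}\leq i-M$, so $\eta_i(x)\neq1$ has probability $\lesssim2^{-M}$ by Lemma \ref{prob} (ii). Altogether, $\Ex\,2^{2mi}\|w_i-g_i\|_2^2\lesssim M^{-1}b_i^2$. Lemma \ref{synth} with $r_i=w_i-g_i$ shows that $\sum(w_i-g_i)$ converges in $\F$. Together with the Cauchy--Schwarz inequality, it also gives
\begin{equation}\label{err1}
\Ex\Bigl\|\sum_i(w_i-g_i)\Bigr\|_\F^2\lesssim M^{-1/2}\sum_ib_i^2 .
\end{equation}

\emph{Step 2: splines.} Put $p_i:=\Pi_{\Gamma_{k(i)+1}}g_i$ and $h_k:=\sum_{k(i)=k}p_i$. If $i$ is good and $k=k(i)$, then the mesh of $\Gamma_{k+1}$ is at most $2^{-i-2M}$. Also, $g_i$ vanishes within distance $2^{-i-M}$ of the boundaries of the rectangles of $\cV_k$. For large $M$, each B-spline occurring in $p_i$ is therefore supported in one of these rectangles. Thus $(h_k)$ is adapted.

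Let $s_i:=g_i-p_i$. For good $i$, \eqref{spline} and \eqref{gi} give
\[
[s_i]\lesssim2^{i-j_{k(i)+1}}b_i,\qquad2^{mi}\|s_i\|_2\lesssim2^{-2M}b_i .
\]
The first estimate implies that
\[
\Bigl[\sum_{k(i)=k}s_i\Bigr]^2\lesssim2^{-4M}\sum_{k(i)=k}b_i^2 .
\]
If $k(i)<k(l)$, then $[p_i,s_l]=0$ by \eqref{orth}. Hence
\[
|[s_i,s_l]|=|[g_i,s_l]|\lesssim\|\nabla^{2m}g_i\|_2\|s_l\|_2\lesssim2^{-2M}2^{m(i-l)}b_ib_l .
\]
We sum these bounds and use the first part of Lemma \ref{synth}. This shows that $\sum s_i$ converges in $\F$ and that
\begin{equation}\label{err2}
\Bigl\|\sum_is_i\Bigr\|_\F^2\lesssim2^{-2M}\sum_ib_i^2 .
\end{equation}
Since $w-h=\sum(w_i-g_i)+\sum s_i$, the first estimate of the lemma follows from \eqref{err1} and \eqref{err2}. The second follows from the first, because $\sum[h_k]^2=[h]^2$ by \eqref{adapted}.
\end{proof}

\section{The sesquilinear form and maximal accretivity}\label{form}

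We define the bounded operator $\cH:\E\to\E^*$ by
\[
\langle\cH u,v\rangle:=\int_\R\fa_t(u(t),v(t))\dd t+\langle H_t\dhalf u,\dhalf v\rangle .
\]
Its part in $L^2$ has domain $\dom(\cH):=\{u\in\E:\cH u\in L^2\}$. The following lemma is the argument of \cite{Kaplan,N1,AN}. It uses nothing about $\fa_t$ except \eqref{ellip}.

\begin{lem}\label{hidden}
There is a structural constant $\theta>0$ such that
\begin{equation}\label{coercive}
\|u\|_\E^2\lesssim\Re\langle\cH u,(1+\theta H_t)u\rangle\qquad(u\in\E).
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item[(i)] Let $U$ be a cube or $\R^n$, let $z\geq0$, and let $G\in\E(U)^*$. There is a unique $u\in\E(U)$ with $\langle zu+\cH u,v\rangle=G(v)$ for all $v\in\E(U)$, and $\|u\|_\E\lesssim\|G\|_{\E(U)^*}$.
\item[(ii)] The part of $\cH$ in $L^2$ is invertible and maximal accretive. After the change of variable $t\mapsto-t$, its adjoint is the operator defined by the forms $(u,v)\mapsto\overline{\fa_{-t}(v,u)}$.
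\end{enumerate}
\end{lem}

\begin{proof}
The operator $H_t$ is skew-adjoint and isometric on $L^2(\R;H_0^m(U))$, and it commutes with $\dhalf$. Hence, for $u\in\E(U)$,
\[
\Re\langle zu+\cH u,(1+\theta H_t)u\rangle\geq z\|u\|_2^2+(c_1-\theta c_2)\|u\|_{L^2(\R;H^m)}^2+\theta\|\dhalf u\|_2^2 .
\]
With $\theta:=c_1/(2c_2)$ this gives \eqref{coercive}. Since $1+\theta H_t$ is an isomorphism of $\E(U)$, the Lax--Milgram lemma gives (i). Next, $\Re\langle\cH u,u\rangle\geq c_1\|u\|_2^2$, and $z+\cH$ maps $\dom(\cH)$ onto $L^2$ by (i). So $\cH$ is invertible and maximal accretive. The same is true for the operator defined by the adjoint form. That operator is contained in $\cH^*$, and so it equals $\cH^*$.
\end{proof}

The resolvents $\cE_\lambda:=(1+\lambda^{2m}\cH)^{-1}$, $\lambda>0$, are therefore contractions on $L^2$.

\section{Local estimates}\label{localsec}

A \emph{box} is the product of a cube in $\R^n$ and an open interval. Write
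\[
\cB(u,\varphi):=\int_\R\bigl(\fa_t(u(t),\varphi(t))-\langle u(t),\partial_t\varphi(t)\rangle\bigr)\dd t .
\]
For a box $R=B\times I$, let $\Sol(R)$ be the space of all $u\in L^2(R)\cap L^2_{\mathrm{loc}}(I;H^m_{\mathrm{loc}}(B))$ such that $\cB(u,\varphi)=0$ for every $\varphi\in C_0^\infty(R)$. The box $aR=aB\times aI$ is concentric with $R$, and all its sides are multiplied by $a$. For $0<r\leq1$ we put
\[
\|u\|_{r,R}^2:=\sum_{l=0}^mr^{2(l-m)}\|\nabla^lu\|_{L^2(R)}^2 .
\]
We call $S=B\times I$ an \emph{$r$-box} if $B$ has side $r/100$ and $I$ has length $r^{2m}/100$.

\begin{lem}\label{cacc}
If $S$ is an $r$-box and $u\in\Sol(6S)$, then $\|u\|_{r,4S}\lesssim r^{-m}\|u\|_{L^2(6S)}$.
\end{lem}

\begin{proof}
We use Widman's hole-filling method \cite{Widman}. Let $\psi\in C_0^\infty(6I)$ satisfy $0\leq\psi\leq1$, $\psi=1$ on $4I$, and $|\psi'|\lesssim r^{-2m}$. For $4\leq a\leq5$ put
\[
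\Phi(a):=\int\psi(t)^2\|\nabla^mu(t)\|_{L^2(aB)}^2\dd t<\infty .
\]
Let $4\leq a<b\leq5$, $\rho:=(b-a)r$ and $W:=bB\setminus\overline{aB}$. Choose $\eta\in C_0^\infty(bB)$ equal to $1$ near $\overline{aB}$, and $\zeta\in C_0^\infty(W)$ equal to $1$ near $\supp\eta\cap\supp(1-\eta)$. We can do so with derivatives of order $l$ bounded by $C\rho^{-l}$. By \eqref{local2},
\[
\fa_t(u,\eta u)=\fa_t(\eta u,\eta u)+\fa_t(\zeta(1-\eta)u,\zeta\eta u).
\]
We apply \eqref{ellip}, and interpolate the intermediate derivatives on cubes of side comparable to $\rho$ that cover $W$. This gives
\[
\|\nabla^mu\|_{L^2(aB)}^2\leq C\Re\fa_t(u,\eta u)+C\|\nabla^mu\|_{L^2(W)}^2+C\rho^{-2m}\|u\|_{L^2(W)}^2
\]
for a.e. $t$. Locally, the equation gives $\partial_tu\in L^2(H^{-m})$. After mollification in $t$, we may therefore test it with $\psi^2\eta u$, and we obtain
\[
\Re\int\psi^2\fa_t(u,\eta u)\dd t=\iint\psi\psi'\eta|u|^2\dd x\dd t\lesssim r^{-2m}\|u\|_{L^2(6S)}^2 .
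\]
Hence $\Phi(a)\leq C(\Phi(b)-\Phi(a))+C\rho^{-2m}\|u\|_{L^2(6S)}^2$, and so
\[
\Phi(a)\leq\frac{C}{C+1}\Phi(b)+(b-a)^{-2m}r^{-2m}\|u\|_{L^2(6S)}^2 .
\]
The standard iteration \cite[Lem.~6.1]{Giusti} gives $\Phi(4)\lesssim r^{-2m}\|u\|_{L^2(6S)}^2$. The lower order derivatives are bounded by interpolation.
\end{proof}

It follows that $\Sol(R)$ is a closed subspace of $L^2(R)$. If $R=B\times I$ and $B$ has side $2^{-i}$, we define
\[
\alpha(f,R):=2^{mi}\min_{u\in\Sol(R)}\|f-u\|_{L^2(R)} .
\]
Then $\alpha(\cdot,R)$ is a seminorm and its square is a quadratic form. A \emph{test box of generation} $i\geq2$ is a box $B\times I$, where $I\in\cI_i$ and $B$ has side $2^{-i}$ and center in $2^{-i-2}\Z^n$. Let $\mathcal R_i$ be the family of these boxes. They have bounded overlap, so
\begin{equation}\label{trivial}
\sum_{R\in\mathcal R_i}\alpha(f,R)^2\lesssim2^{2mi}\|f\|_2^2 .
\end{equation}
Let $\mathcal R_i'$ be the family obtained from $\mathcal R_i$ by the translation $t\mapsto t+1/3$.

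\begin{lem}\label{glue}
If $f\in L^2(\ree)$, $i\geq2$ and $2^{-i-1}<\lambda\leq2^{-i}$, then
\[
\lambda^{-2m}\|f-\cE_\lambda f\|_2^2\lesssim\sum_{R\in\mathcal R_i\cup\mathcal R_i'}\alpha(f,R)^2=:\gamma^2 .
\]
\end{lem}

\begin{proof}
Put $r:=2^{-i}$ and tile $\ree$ by a lattice of $r$-boxes $S$. Since $2^{2mi}\equiv1$ modulo $3$, the time intervals of $\mathcal R_i'$ are those of $\mathcal R_i$ shifted by a third of their length. Hence each $10S$ lies in some $R_S\in\mathcal R_i\cup\mathcal R_i'$, and each box is chosen a bounded number of times. Let $u_S$ be the orthogonal projection of $f$ onto $\Sol(R_S)$. Let $\phi_S\in C_0^\infty(2S)$ form a partition of unity with $|\nabla^l\phi_S|\lesssim r^{-l}$ and $|\partial_t\phi_S|\lesssim r^{-2m}$. Put $g:=\sum\phi_Su_S$. Then $r^{-m}\|f-g\|_2\lesssim\gamma$, and $g\in L^2(\R;H^m)$ by Lemma \ref{cacc}.

Write $S'\sim S$ if $2S$ and $2S'$ intersect. In that case $2S'\subset4S$ and $6S\subset10S'$. So $U:=u_{S'}-u_S$ belongs to $\Sol(6S)$, and Lemma \ref{cacc} gives
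\[
\|U\|_{r,4S}\lesssim\alpha(f,R_S)+\alpha(f,R_{S'}).
\]
Let $\varphi\in C_0^\infty(\ree)$. Since $\cB(u_S,\phi_S\varphi)=0$, locality gives
\[
\cB(g,\varphi)=\sum_S\sum_{S'\sim S}\cB\bigl(\phi_{S'}(u_{S'}-u_S),\phi_S\varphi\bigr).
\]
Subtracting $\cB(U,\phi_{S'}\phi_S\varphi)=0$, we see that a term in this sum equals
\[
\int_\R\bigl(\fa_t(\phi_{S'}U,\phi_S\varphi)-\fa_t(U,\phi_{S'}\phi_S\varphi)\bigr)\dd t+\langle U\partial_t\phi_{S'},\phi_S\varphi\rangle .
\]
This is bounded by $C\|U\|_{r,4S}\|\varphi\|_{r,2S}$. Therefore
\begin{equation}\label{Hg}
|\cB(g,\varphi)|\lesssim\gamma\bigl(r^{-m}\|\varphi\|_2+\|\varphi\|_{L^2(\R;H^m)}\bigr).
\end{equation}
In particular, $\partial_tg\in L^2(\R;H^{-m})$, and $g\in\E$ by Plancherel's theorem. By density, \eqref{Hg} holds for $\langle\cH g,\varphi\rangle$ and all $\varphi\in\E$.

The function $u:=g-\cE_\lambda g\in\E$ solves $\lambda^{-2m}u+\cH u=\cH g$. Testing with $u$, taking real parts and using \eqref{Hg}, we get $\lambda^{-m}\|u\|_2\lesssim\gamma$. Finally, $\|f-\cE_\lambda f\|_2\leq2\|f-g\|_2+\|u\|_2$.
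\end{proof}

\section{Estimates related to the principal part approximation}\label{principal}

Consider a random tree. A test box $R\in\mathcal R_i$ \emph{belongs to} $\Delta'\in\cV_k$ if $R\subset\Delta'$ and $j_k\leq i<j_{k+1}$. We then write $R\prec\Delta'$. A test box belongs to at most one node. The first lemma allows us to replace a sum of inputs by the polynomials $P_{\Delta'}$.

\begin{lem}\label{pp}
Let $P\in\cP$, let $(h_k)$ be adapted with $\sum[h_k]^2<\infty$, and put $h:=\sum h_k$. Then
\[
\sum_k\sum_{\Delta'\in\cV_k}\sum_{R\prec\Delta'}\alpha(P+h-P_{\Delta'},R)^2\lesssim2^{4mJ}\sum_k[h_k]^2 .
\]
\end{lem}

\begin{proof}
On $\Delta'\in\cV_k$ we have $P+h-P_{\Delta'}=\sum_{l\geq k}h_l$. By \eqref{trivial} and \eqref{adapted}, the $k$-th term is bounded by a constant times
\[
2^{2mj_{k+1}}\Bigl\|\sum_{l\geq k}h_l\Bigr\|_2^2\lesssim2^{4mJ}\Bigl(\sum_{l\geq k}2^{m(j_k-j_l)}[h_l]\Bigr)^2 .
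\]
Now sum over $k$, using $j_l-j_k\geq l-k$.
\end{proof}

From now on, a \emph{positive form} is the quadratic form of a positive semi-definite Hermitian form on $\cP$. If $q$ is a positive form attached to a child $\Delta'$ and $h$ is an input, then $q(P+h)$ means the value of $q$ at the polynomial that agrees with $P+h$ on $\Delta'$. The next lemma replaces all pointwise information on the coefficients.

\begin{lem}\label{Y}
To every node $\Delta=(Q,I,j)$ one can attach a positive form $Y_\Delta$ such that, for all $P\in\cP$, the following hold.
\begin{enumerate}
\item[(i)] If $\varphi\in L^2(I;H_0^m(Q))$, then $\bigl|\int_I\fa_t(P,\varphi(t))\dd t\bigr|\lesssim Y_\Delta(P)^{1/2}[\varphi]$.
\item[(ii)] For every subdivision $\sigma$ and every input $h$ for $(\Delta,\sigma)$,
\[
\sum_{\Delta'}Y_{\Delta'}(P+h)\leq Y_\Delta(P)+[h]^2,
\]
where the sum runs over the children of $\Delta$.
\end{enumerate}
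\end{lem}

\begin{proof}
Fix $t$ and write $\fa_t=\fh_1+\mathrm{i}\fh_2$ with Hermitian forms $\fh_1,\fh_2$. They satisfy \eqref{local2}. By \eqref{poincare}, there is a structural constant $\Lambda$ such that $|\fh_l(w,w)|\leq\Lambda[w]^2$ whenever $w\in H_0^m(Q)$ and $Q$ has sides at most $1$. For each of the four forms $\fh=\pm\fh_1,\pm\fh_2$, put
\[
Z_Q^\fh(P):=\sup_{w\in H_0^m(Q)}\bigl(2\Re\fh(P,w)+\fh(w,w)-2\Lambda[w]^2\bigr).
\]
The form $2\Lambda[w]^2-\fh(w,w)$ lies between $\Lambda[w]^2$ and $3\Lambda[w]^2$. It defines a Hilbert norm on $H_0^m(Q)$, and $Z^\fh_Q(P)$ is the square of the dual norm of $\fh(P,\cdot)$. Thus $Z_Q^\fh$ is a positive form, and
\begin{equation}\label{Zlow}
|\fh(P,w)|^2\leq3\Lambda Z_Q^\fh(P)[w]^2\qquad(w\in H_0^m(Q)).
\end{equation}

Let $Q'$ range over the rectangles of the children of $\Delta$, and write $h=h(t)$. In the supremum, take $w=h+\sum w_{Q'}$ with $w_{Q'}\in H_0^m(Q')$. By \eqref{orth}, $[w]^2=[h]^2+\sum[w_{Q'}]^2$. By \eqref{local2}, different $w_{Q'}$ do not interact, and $\fh(P+h,w_{Q'})$ depends only on the restriction of $P+h$ to $Q'$. Maximizing over each $w_{Q'}$ separately, we obtain
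\[
Z_Q^\fh(P)\geq2\Re\fh(P,h)+\fh(h,h)-2\Lambda[h]^2+\sum_{Q'}Z_{Q'}^\fh(P+h).
\]
When we add these four inequalities, the terms $2\Re\fh(P,h)+\fh(h,h)$ cancel.

Each $Z_Q^\fh(P)$ is a bounded function of $t$. It is measurable, since the supremum can be taken over a countable set. Define
\[
Y_\Delta(P):=\frac1{8\Lambda}\int_I\sum_\fh Z_Q^\fh(P)\dd t .
\]
Then (ii) follows by integration over $I$, and (i) follows from \eqref{Zlow}.
\end{proof}

The last lemma of this section is where we use that $\cP$ has finite dimension.

\begin{lem}\label{cramer}
Let $O$, $Y$, $\mu$ be positive forms such that $O\leq C_0Y$ and $\mu$ vanishes on the null space of $Y$. Given $P\in\cP$ and $s>0$, let $P^s$ be any minimizer of $P'\mapsto O(P')+s^{-1}Y(P-P')$. Then
\[
\mu(P)\leq C(d,C_0)\sum_{s=2}^{d+1}\mu(P^s).
\]
\end{lem}

\begin{proof}
All three forms are defined on the quotient of $\cP$ by the null space of $Y$, and we work there. Then $Y$ is an inner product, and $O$ is represented by a self-adjoint operator $T$ with $0\leq T\leq C_0$. The Euler--Lagrange equation reads $(1+sT)P^s=P$. By Cramer's rule,
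\[
p(s):=\det(1+sT)(1+sT)^{-1}P
\]
is a polynomial in $s$ of degree at most $d-1$, and $p(0)=P$. Lagrange interpolation gives
\[
P=\sum_{s=2}^{d+1}\ell_s\det(1+sT)P^s,
\]
with numbers $\ell_s$ that depend only on $d$. Since $|\det(1+sT)|\leq(1+sC_0)^d$, the claim follows from the triangle inequality for $\mu^{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Maximal accretivity was proved in Lemma \ref{hidden}. Recall that an invertible maximal accretive operator $T$ in a Hilbert space satisfies $\sqrt{T^*}=(\sqrt T)^*$, and that $\dom(T)$ is a core for $\sqrt T$. Moreover,
\begin{equation}\label{McI}
\|\sqrt Tf\|^2\sim\int_0^\infty\|f-(1+sT)^{-1}f\|^2\,\frac{\mathrm ds}{s^2}
\end{equation}
with absolute constants, and $f\in\dom(\sqrt T)$ if and only if the integral is finite. See \cite{Mc86} and \cite[Ch.~3, 6, 7]{Haase}. We first show that the theorem follows from the quadratic estimate
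\begin{equation}\label{quad}
\int_0^\infty\lambda^{-2m}\|f-\cE_\lambda f\|_2^2\,\frac{\mathrm d\lambda}\lambda\lesssim\|f\|_\E^2\qquad(f\in\E).
\end{equation}

By \eqref{McI} and \eqref{quad}, we have $\E\subset\dom(\sqrt\cH)$ and $\|\sqrt\cH f\|_2\lesssim\|f\|_\E$. By Lemma \ref{hidden} (ii), the same holds for $\cH^*$. If $u\in\dom(\cH)$, then \eqref{coercive} gives
\[
\|u\|_\E^2\lesssim|\langle\sqrt\cH u,\sqrt{\cH^*}(1+\theta H_t)u\rangle|\lesssim\|\sqrt\cH u\|_2\|u\|_\E .
\]
Since $\dom(\cH)$ is a core, we conclude that $\dom(\sqrt\cH)\subset\E$ and $\|u\|_\E\lesssim\|\sqrt\cH u\|_2$. The statement for $\cH^*$ follows by reversing time. It remains to prove \eqref{quad}.

\subsection{Reduction of \eqref{quad} to an approximation by local solutions}
The main estimate of the paper is the following.

\begin{lem}\label{key}
For all $f\in\F$,
\[
\sum_{i\geq2}\sum_{R\in\mathcal R_i}\alpha(f,R)^2\lesssim\|f\|_\F^2 .
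\]
\end{lem}

Assume this lemma and let $f\in\E$. By Lemma \ref{EF}, the sum is $\lesssim\|f\|_\E^2$. Our assumptions and the norm of $\E$ are invariant under translations in time, so the same bound holds with $\mathcal R_i'$ in place of $\mathcal R_i$. Lemma \ref{glue} now bounds the part $\lambda\leq1/4$ of the integral in \eqref{quad}. The other part is $\lesssim\|f\|_2^2$. Hence it suffices to prove Lemma \ref{key}.

Fix an integer $\kappa\geq2$. In the rest of the proof we use only test boxes of generation at most $\kappa$, and the notation $R\prec\Delta$ is restricted to these. Let $K$ be the best constant in
\begin{equation}\label{K}
\sum_{i=2}^\kappa\sum_{R\in\mathcal R_i}\alpha(f,R)^2\leq K^2\|f\|_\F^2\qquad(f\in\F).
\end{equation}
It is finite by \eqref{trivial}. We have to bound it independently of $\kappa$. Let $M$ be as in Lemma \ref{approx}, and put
\begin{equation}\label{delta}
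\delta:=\bigl(2^{4mJ}+M^{-1/2}K^2\bigr)^{-1}.
\end{equation}

For a node $\Delta=(Q,I,j)$ with subdivision $\sigma$, define the positive form
\[
\mu_\Delta(P):=\Ex\sum_{R\prec\Delta}\alpha(P,R)^2,
\]
where the expectation is over $\sigma$. We define positive forms $O_\Delta$ by downward induction on $j$. If $j>\kappa$, then $O_\Delta:=0$. Otherwise,
\begin{equation}\label{O}
O_\Delta(P):=\delta\mu_\Delta(P)+\Ex\min_h\Bigl([h]^2+\sum_{\Delta'}O_{\Delta'}(P+h)\Bigr).
\end{equation}
Here $h$ ranges over the inputs for $(\Delta,\sigma)$, and $\Delta'$ over the children of $\Delta$. The minimum is attained at a unique input, which depends linearly on $P$, so $O_\Delta$ is indeed a positive form. It is finite: choosing $h=0$, induction shows that $O_\Delta(P)$ is at most $\delta$ times the sum of $\alpha(P,R)^2$ over the finitely many test boxes in $\Delta$. Note that \eqref{O} also holds, trivially, if $j>\kappa$.

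\subsection{Construction of the test functions}
We use hidden coercivity to correct a polynomial to a solution.

\begin{lem}\label{test}
Let $\Delta=(Q,I,j)$ be regular and $P\in\cP$. There is $w\in\F(\Delta)$ such that $P+w\in\Sol(Q\times I)$ and $\|w\|_\F^2\lesssim Y_\Delta(P)$.
\end{lem}

\begin{proof}
By Lemma \ref{Y} (i), the functional $G(\varphi):=-\int_I\fa_t(P,\varphi(t))\dd t$ has norm $\lesssim Y_\Delta(P)^{1/2}$ on $\E(Q)$. Let $u\in\E(Q)$ be the solution given by Lemma \ref{hidden} (i) with $z=0$, and put $w:=1_Iu$. Since $P$ does not depend on $t$, we have $\cB(P+w,\varphi)=0$ for all $\varphi\in C_0^\infty(Q\times I)$. The estimate follows from Lemma \ref{EF}.
\end{proof}

\begin{lem}\label{OY}
There is a structural constant $C_0$ such that $O_\Delta\leq C_0Y_\Delta$ for every regular node $\Delta$.
\end{lem}

\begin{proof}
Given $P$, let $w$ be as in Lemma \ref{test}. Let $(h_k)$ be the adapted sequence provided by Lemma \ref{approx} for this $w$. Conditionally on $\sigma_1,\dots,\sigma_k$, we apply \eqref{O} at each $\Delta'\in\cV_k$ to the polynomial $P_{\Delta'}$, and we use $1_{\Delta'}h_k$ as a competitor in the minimum. We then sum over $\Delta'$ and iterate. After a bounded number of steps we have $j_k>\kappa$, and so
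\[
O_\Delta(P)\leq\delta\,\Ex\sum_k\sum_{\Delta'\in\cV_k}\sum_{R\prec\Delta'}\alpha(P_{\Delta'},R)^2+\Ex\sum_k[h_k]^2 .
\]
Every box $R$ in this sum lies in $\Delta$, where $P+w$ is a solution. Hence
\[
\alpha(P_{\Delta'},R)\leq\alpha(P+h-P_{\Delta'},R)+\alpha(h-w,R).
\]
By Lemma \ref{pp}, \eqref{K} and Lemma \ref{approx},
\[
O_\Delta(P)\lesssim\bigl(\delta\,2^{4mJ}+\delta M^{-1/2}K^2+1\bigr)\|w\|_\F^2=2\|w\|_\F^2\lesssim Y_\Delta(P).\qedhere
\]
\end{proof}

\subsection{Verifying the approximation estimate}
For every node $\Delta$, put
\[
X_\Delta^s(P):=\min_{P'\in\cP}\bigl(O_\Delta(P')+s^{-1}Y_\Delta(P-P')\bigr),\qquad X_\Delta:=\sum_{s=2}^{d+1}X_\Delta^s .
\]
These are positive forms. Let $\varepsilon_\Delta:=1$ if $\Delta$ is regular, and $\varepsilon_\Delta:=0$ otherwise.

\begin{lem}\label{dissip}
There is a structural constant $c>0$ with the following property. Let $\Delta$ be a node, let $P\in\cP$, and let $h$ be an input for $(\Delta,\sigma)$ that depends measurably on $\sigma$. Then
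\[
c\,\delta\,\varepsilon_\Delta\,\mu_\Delta(P)+\Ex\sum_{\Delta'}X_{\Delta'}(P+h)\leq X_\Delta(P)+d\,\Ex[h]^2 .
\]
\end{lem}

\begin{proof}
Let $s\geq2$, and let $P^s$ be a minimizer in the definition of $X_\Delta^s(P)$. Let $g$ be the optimal input in \eqref{O} for $P^s$, so that
\[
O_\Delta(P^s)=\delta\mu_\Delta(P^s)+\Ex[g]^2+\Ex\sum_{\Delta'}O_{\Delta'}(P^s+g).
\]
On each child, we use $P^s+g$ as a competitor in the definition of $X_{\Delta'}^s(P+h)$. We then apply Lemma \ref{Y} (ii) to the polynomial $P-P^s$ and the input $h-g$. This gives
\[
\sum_{\Delta'}X_{\Delta'}^s(P+h)\leq\sum_{\Delta'}O_{\Delta'}(P^s+g)+s^{-1}Y_\Delta(P-P^s)+s^{-1}[h-g]^2 .
\]
Since $s\geq2$, the last term is at most $[h]^2+[g]^2$. Taking expectations, we find
\[
\delta\mu_\Delta(P^s)+\Ex\sum_{\Delta'}X_{\Delta'}^s(P+h)\leq X_\Delta^s(P)+\Ex[h]^2 .
\]
We sum over $s=2,\dots,d+1$. If $\Delta$ is not regular, we are done. If it is regular, then $\delta\mu_\Delta\leq O_\Delta\leq C_0Y_\Delta$ by \eqref{O} and Lemma \ref{OY}. Hence Lemma \ref{cramer} gives $\mu_\Delta(P)\lesssim\sum_s\mu_\Delta(P^s)$.
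\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Let $\Delta=(Q,I,0)$ be a regular node. Suppose first that $f\in\F(\Delta)$ is supported in $\frac14Q\times I$. Let $(h_k)$ be the adapted sequence provided by Lemma \ref{approx} for $w=f$, and define the polynomials $P_{\Delta'}$ starting from $P=0$. Conditionally on $\sigma_1,\dots,\sigma_k$, we apply Lemma \ref{dissip} at each $\Delta'\in\cV_k$, with the polynomial $P_{\Delta'}$ and the input $1_{\Delta'}h_k$. When we sum over all nodes, the terms involving $X$ telescope. Since $X_\Delta(0)=0$, we obtain
\begin{equation}\label{tele}
\Ex\sum_k\sum_{\Delta'\in\cV_k}\varepsilon_{\Delta'}\sum_{R\prec\Delta'}\alpha(P_{\Delta'},R)^2\lesssim\delta^{-1}\,\Ex\sum_k[h_k]^2\lesssim\delta^{-1}\|f\|_\F^2 .
\end{equation}

Let $R=B\times I'\in\mathcal R_i$, $i\leq\kappa$, be a test box with $\alpha(f,R)\neq0$. Then $B\subset\frac34Q$ and $I'\subset I$. We claim that, if $M$ is large, $R$ belongs to a regular node with probability at least $1/2$. Put $k:=k(i)$. If $k=0$, then $R\prec\Delta$. If $k\geq1$, consider the following three events.
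\begin{enumerate}
\item[(a)] $j_k>i-M$.
\item[(b)] $j_k\leq i-M$, and $B$ meets a hyperplane of $\Gamma_k$.
\item[(c)] The cube $B^*$ of side $2^{1-j_k}$ concentric with $B$ meets a hyperplane of one of the lattices $\Gamma_1,\dots,\Gamma_{k-1}$.
\end{enumerate}
By Lemma \ref{prob}, their probabilities are $\lesssim M^{-1}$, $\lesssim2^{-M}$ and $\lesssim2^{-J}$, respectively. If none of them occurs, then $B$ lies in a cube $Q'$ of $\Gamma_k$, and $Q'\subset B^*\subset Q$. No earlier hyperplane meets $Q'$, so $Q'$ is the rectangle of a regular node in $\cV_k$ to which $R$ belongs. This proves the claim.

It follows that
\[
\sum_{i=2}^\kappa\sum_{R\in\mathcal R_i}\alpha(f,R)^2\leq2\,\Ex\sum_k\sum_{\Delta'\in\cV_k}\varepsilon_{\Delta'}\sum_{R\prec\Delta'}\alpha(f,R)^2 .
\]
On the right we use
\[
\alpha(f,R)\leq\alpha(P_{\Delta'},R)+\alpha(h-P_{\Delta'},R)+\alpha(f-h,R).
\]
The first term is handled by \eqref{tele}, the second by Lemma \ref{pp}, and the third by \eqref{K}. Together with Lemma \ref{approx} and \eqref{delta}, this gives
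\begin{equation}\label{almost}
\sum_{i=2}^\kappa\sum_{R\in\mathcal R_i}\alpha(f,R)^2\lesssim\bigl(2^{4mJ}+M^{-1/2}K^2\bigr)\|f\|_\F^2 .
\end{equation}

Now let $f\in\F$ be arbitrary. Take a smooth partition of unity $(\chi_y)$ on $\R^n$, $y\in\frac18\Z^n$, consisting of translates of one function, with $\chi_y$ supported in the cube of side $1/4$ centered at $y$. Each function $\chi_y1_If$, $I\in\cI_0$, is of the type just considered, and
\[
\sum_{y,I}\|\chi_y1_If\|_\F^2\lesssim\|f\|_\F^2 .
\]
Each test box meets a bounded number of their supports. Hence \eqref{almost} holds for all $f\in\F$. In other words,
\[
K^2\leq C\bigl(2^{4mM^2}+M^{-1/2}K^2\bigr)
\]
with a structural constant $C$. We fix $M$ so large that $CM^{-1/2}\leq1/2$. Since $K$ is finite, we obtain $K\lesssim1$, and we can let $\kappa\to\infty$.
\end{proof}

This proves \eqref{quad}, and hence Theorem \ref{main}.

\subsection{Proof of Corollary \ref{cor}}
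(i) Take $\fa_t=\fa$ for all $t$. After a Fourier transform in $t$, the operator $(1+s\cH)^{-1}$ acts as $(1+\mathrm is\tau+sL)^{-1}$, which is bounded and norm continuous in $\tau$. Let $u\in H^m$, let $\psi\in C_0^\infty(\R)$ have $L^2$ norm $1$, and put $f_\epsilon(x,t):=\epsilon^{1/2}\psi(\epsilon t)u(x)$. As $\epsilon\to0$, we have $\|f_\epsilon\|_\E\to\|u\|_{H^m}$ and, for each $s>0$,
\[
\|f_\epsilon-(1+s\cH)^{-1}f_\epsilon\|_2\to\|u-(1+sL)^{-1}u\|_2 .
\]
By \eqref{quad}, Fatou's lemma and \eqref{McI}, we get $u\in\dom(\sqrt L)$ and $\|\sqrt Lu\|_2\lesssim\|u\|_{H^m}$. The same holds for $L^*$. For $u\in\dom(L)$, it follows that
\[
c_1\|u\|_{H^m}^2\leq|\langle\sqrt Lu,\sqrt{L^*}u\rangle|\lesssim\|\sqrt Lu\|_2\|u\|_{H^m}.
\]
Since $\dom(L)$ is a core for $\sqrt L$, the proof of (i) is complete.

(ii) The homogeneous assumptions are invariant under the dilations $(x,t)\mapsto(\rho x,\rho^{2m}t)$, and adding the inner product of $L^2$ to the forms gives \eqref{ellip}. Thus Theorem \ref{main} and a dilation show that $\dom(\sqrt{z+\cH})=\E$ and
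\[
\|\sqrt{z+\cH}\,u\|_2\sim z^{1/2}\|u\|_2+\|\nabla^mu\|_2+\|\dhalf u\|_2,
\]
uniformly in $z>0$. The operator $\cH$ is maximal accretive. Hence $\dom(\sqrt{z+\cH})=\dom(\sqrt\cH)$, and $\sqrt{z+\cH}\,u\to\sqrt\cH\,u$ as $z\to0$, see \cite[Prop.~3.1.9]{Haase}. This proves the claim for $\cH$. The same argument, based on (i), applies to $L$. \qed

\end{document}
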